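\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\CC}{\mathbf C}
\newcommand{\B}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\XX}{\mathcal X}
\newcommand{\Zb}{\overline{\mathbb Z}_p}
\newcommand{\GL}{\mathrm{GL}}

\title{Congruences modulo prime powers of Hecke eigenvalues in rank $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kiming, Rustom and Wiese conjectured that the eigenforms of a fixed level and of all weights fall into finitely many classes modulo $p^m$. We prove such finiteness statements for conjugate self-dual automorphic representations of $\GL_n$, for every $n$ and every $m$. All weights are allowed when the components at $p$ are principal series whose characters have distinct wild conductors. When the level is prime to $p$, we allow weights with one unbounded entry at each place, such as the scalar weights of Picard modular forms. We assume that $p$ splits completely, that the Taylor--Wiles hypothesis holds, and that the residual representation satisfies a condition at $p$ which holds generically. The proof rests on a theorem about families of $p$-adic differential equations, which needs no non-Liouville hypothesis.
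\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
At a fixed level, the number of Hecke eigenforms grows without bound with the weight, and their Galois representations tend to be Zariski dense in the deformation space. They are nevertheless expected to be sparse for the $p$-adic metric: only finitely many should remain distinct modulo a given power of $p$. Equivalently, every eigenform should be congruent modulo $p^m$ to an eigenform of the same level and of bounded weight. The difficulty is that the usual bounds of integral $p$-adic Hodge theory depend on the weight.

\subsection{Congruences between automorphic forms}
Modulo the maximal ideal of $\Zb$, finiteness is due to Serre, Tate and Jochnowitz \cite{Jo82} for modular forms, and to Ash and Stevens \cite{AS86} for the cohomology of arithmetic groups. For higher powers of $p$ there is the following prediction.

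\begin{conjecture}[Kiming--Rustom--Wiese \cite{KRW16}]
For fixed $N$, $p$ and $m$, the normalised cuspidal eigenforms of level $N$ and arbitrary weight have finitely many reductions modulo $p^m$.
\end{conjecture}

In level $1$, Hatada \cite{Ha79} established this modulo $8$ and Rustom \cite{Ru17} modulo $128$. Rustom's argument verifies identities between modular symbols by computer, and he explains why it stops at that modulus. In general, an eigenform is congruent to a form of bounded weight \cite{KRW16}, but that form need not be an eigenform in characteristic $0$. The conjecture is also related in \cite{KRW16} to Buzzard's question on the degrees of $p$-adic Hecke fields \cite{Bu05}.

Our subject is the same problem for $\GL_n$ with $n\ge3$. We know of no earlier finiteness theorem modulo higher powers of $p$ in this setting.

\subsection{Results and strategy}
We need two definitions.

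\begin{definition}
Finite order characters $\chi_1,\dots,\chi_n$ of $\Z_p^\times$ are \emph{nested} if the restrictions of $\chi_2/\chi_1,\dots,\chi_n/\chi_1$ to $1+p\Z_p$ have pairwise distinct orders.
\end{definition}

For example, characters of conductors $1,1,p^2,p^3,\dots,p^{n-1}$ are nested. For $n=3$ the triple $(1,1,\chi)$ is nested whenever $\chi$ has conductor at least $p^2$.

\begin{definition}
A representation $\bar\rho:G_{\Q_p}\to\GL_n(\overline{\mathbb F}_p)$ is \emph{covered} if the special fibre of each of its crystalline lifting rings of regular weight lies, as a set, in a union of potentially diagonalisable components of such rings (of any regular weights).
\end{definition}

Every smooth point of the reduced Emerton--Gee stack is covered (Lemma~\ref{covered}), so the condition holds on a dense open substack. It holds for all $\bar\rho$ if all crystalline representations are potentially diagonalisable.

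Fix an isomorphism $\mathbb C\cong\overline{\Q}_p$.

\begin{theorem}\label{main}
Let $F$ be a CM field, $p\ge2(n+1)$ a prime that splits completely in $F$, and $S$ a finite set of places containing those above $p$. Let $\bar r:G_F\to\GL_n(\overline{\mathbb F}_p)$ be irreducible on $G_{F(\zeta_p)}$ and covered at each $v\mid p$. For each $v\mid p$, fix one of the following conditions on an automorphic representation $\Pi$.
\begin{enumerate}[(A)]
\item The component $\Pi_v$ is a principal series whose characters restrict on $\Z_p^\times$ to a given nested tuple. The weight at $v$ is arbitrary.
\item The component $\Pi_v$ is unramified, and at least $n-1$ entries of the weight at $v$ lie in a given finite interval.
\end{enumerate}
Consider all regular algebraic, conjugate self-dual, cuspidal $\Pi$ on $\GL_n(\mathbb A_F)$ that are unramified outside $S$, have residual representation $\bar r$, and satisfy these conditions. For every $m\ge1$, their systems of Hecke eigenvalues away from $S$ have finitely many reductions modulo $p^m\Zb$.
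\end{theorem}

We deduce this from Theorem~\ref{galois}, which assumes neither self-duality nor anything about the residual representation. It says that if a family of Galois representations has a finite crystalline locus in each weight separately, then its points of type (A) or (B), of all weights together, are finite in number modulo $p^m$. We do not settle the case of level prime to $p$ and unrestricted weights when $n\ge3$. The obstacle is described at the end of Section~\ref{s:rigid}.

The proof starts from the differential equation carried by the $(\varphi,\Gamma)$-module. At a point of type (A) or (B) this equation has a full set of solutions, whatever the weight. Hence its radii of convergence are maximal, and we call it solvable. Solvability is a closed condition. We show that the solvable locus is compact as a Berkovich space (Section~\ref{s:bounded}), and that under (A) or (B) it is detected on finitely many annuli (Section~\ref{s:rigid}). The second fact is a $p$-adic counterpart of the rigidity of hypergeometric equations.

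The central step, in Sections~\ref{s:diff}--\ref{s:loci}, is that such a locus contains only classical points. On an annulus, the locus with prescribed exponents is cut out by equations whose degree is very small compared with their precision, and B\'ezout's theorem then applies. We prove the finiteness theorems in Sections~\ref{s:galois} and~\ref{s:auto}, assuming the two statements whose proofs come last.

\section{Differential modules and radii of convergence}\label{s:diff}

Throughout, $p$ is odd, $|p|=1/p$ and $\omega=p^{-1/(p-1)}$. Analytic spaces are those of Berkovich.

Let $L$ be a complete extension of $\Cp$, and let $\FF$ be the completion of $L(u)$ for the Gauss norm with $|u|=r$. Put $\nabla=u\,d/du$, so that $\binom\nabla k=\frac{u^k}{k!}(d/du)^k$. A differential module $M$ of rank $n$ over $\FF$ has radii of convergence $R_1\le\dots\le R_n\le r$ on the generic disc. Put
\[h(M)=\log(r/R_1),\qquad H(M)=\sum_i\log(r/R_i).\]
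Thus $h\le H\le nh$. We call $M$ \emph{pure} if its radii are equal, and \emph{solvable} if $h(M)=0$. We use the following facts from \cite[Chapters 9--11]{Ke10}.

\begin{enumerate}[(D1)]
\item The module $M$ is a direct sum of pure modules. For any norm on $M$,
\[h(M)=\limsup_k\frac1k\log\Bigl\|\binom\nabla k\Bigr\|=\inf_k\frac1k\log\Bigl(\omega^{-k}\Bigl\|k!\binom\nabla k\Bigr\|\Bigr).\]
The spectral radius of $\nabla$ is $\max(1,\omega e^{h(M)})$.
\item If $h(M)<\log(1/\omega)$, then $\mu_p$ acts on $M$ by Taylor series. The invariants form the \emph{antecedent}, a module in the variable $u^p$ with radii $R_i^p$. If $M$ is pure and $h(M)\ge\log(1/\omega)$, then $M$ remains pure as a module of rank $pn$ in the variable $u^p$.
\item On an annulus, $h$ and $H$ are convex piecewise linear functions of $\log r$. The slopes of $H$ are integers, and in rank at most $2$ those of $h$ lie in $\frac12\Z$. The radii are also continuous along segments in any affinoid domain of the line \cite{Pu15}.
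\end{enumerate}

The next lemma is a version of the estimate of Dwork and Robba \cite{DR80}.

\begin{lemma}\label{DR}
Let $V$ be a normed $\FF$-space of dimension $n$. Let $\Delta$ be an additive operator with $\Delta(av)=\sigma(a)\Delta v+\delta(a)v$, where $\sigma$ is an isometric automorphism of $\FF$ and $\|\delta\|\le\theta$. Suppose that $\|\Delta\|\le B$ and that the spectral radius of $\Delta$ is at most $\theta\le B$. Then $|v|^*=\sup_i\theta^{-i}|\Delta^iv|$ is an $\FF$-norm, $\|\Delta\|^*\le\theta$, and $|v|\le|v|^*\le(B/\theta)^{n-1}|v|$.
\end{lemma}

\begin{proof}
We may assume $\theta<B$. Take $\theta<\theta_1<B$ and $\kappa>1$. By the Leibniz rule, $\sup_i\theta_1^{-i}|\Delta^iv|$ is an $\FF$-norm for which $\Delta$ has norm at most $\theta_1$. Choose a basis $(e_a)$ that is orthogonal up to the factor $\kappa$ for both this norm and the given one. Write $\Delta e_b=\sum N_{ab}e_a$, and give the arrow $b\to a$ the weight $|N_{ab}||e_a|/(\kappa\theta_1|e_b|)$. Each weight is at most $B/\theta_1$, and the product along any cycle is at most $1$.

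Let $w_b$ be the largest product along a path starting at $b$. Then $1\le w_b\le(B/\theta_1)^{n-1}$. For the diagonal norm giving $e_b$ the length $w_b|e_b|$, the operator $\Delta$ has norm at most $\kappa\theta_1$. Letting $\kappa\to1$ and $\theta_1\to\theta$ gives $\|\Delta^i\|\le(B/\theta)^{n-1}\theta^i$ for each $i$.
\end{proof}

Define the \emph{depth} $\lambda(M)\in\Z_{\ge0}\cup\{\infty\}$ by requiring, for $j\ge1$, that
\[\lambda(M)\ge j\iff h(M)<p^{1-j}\log(1/\omega).\]
In that case there is a $j$th antecedent $M_j$, with derivation $\nabla_j=p^{-j}\nabla$, and $M=\bigoplus_{a\in\Z/p^j}u^aM_j$. Write $E_a$ for the corresponding projectors.

Let $\DD_j$ be the union of the discs $|X-a|\le p^{-j}$ with $a\in\Z$. A \emph{binomial} is a polynomial $\binom{X-c}{k}$ with $c\in\Z$. Each class modulo $p^i$ contains $\lfloor k/p^i\rfloor$ or $\lceil k/p^i\rceil$ of its roots. Consequently:
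\begin{enumerate}[(B1)]
\item its sup norm on each disc of $\DD_j$ is at least $p^{-j}$;
\item if $k\le p^j$, this norm is at most $1$, and it is at most $kp^{-j}$ if the disc contains a root.
\end{enumerate}

\begin{lemma}\label{calculus}
Give $M$ the sup norm of a basis $(e_b)$, and suppose $\|\nabla\|\le B$. There is a constant $C=C(p,n,B)$ with the following properties for all $j\ge1$.
\begin{enumerate}[(i)]
\item If $\lambda(M)>j$, then $\|P(\nabla)E_a\|\le p^{Cj}\sup_{|X-a|\le p^{-j}}|P|$ for every polynomial $P$.
\item If $\lambda(M)>j$ and the matrix of $\nabla$ is changed by at most $p^{-Cj}$, then the new module has depth at least $j$.
\item If $\lambda(M)\le j$ and $P$ is a product of $q$ binomials, then $\max_b|P(\nabla)e_b|\ge p^{-(C+q)j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We adjust the norm on each $M_i$ in turn. Lemma~\ref{DR} makes $\|\nabla_i\|$ equal to the spectral radius of $\nabla_i$, which is $1$ if $i<\lambda(M)$. In that case $\nabla_i-a$ is topologically nilpotent on $u^{ap^i}M_{i+1}$. The projector onto this summand is therefore $\lim_k(1-(\nabla_i-a)^{p-1})^{p^k}$, and the summands are orthogonal. On $M_{i+1}$ we have $\|\nabla_{i+1}\|\le p$, so the next adjustment costs a factor of at most $p^{n-1}$. For every $i\le\lambda(M)$ we obtain an $\FF$-norm on $M$, within a factor $(Bp^i)^{n-1}$ of the given one, for which the $u^aM_i$ are orthogonal and $\|\nabla_i\|$ is the spectral radius.

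If $\lambda(M)>j$, take $i=j$. Then $\|(\nabla-a)E_a\|\le p^{-j}$ for the new norm, which gives (i).

For (ii), write the perturbed operator as $\sum aE_a+\epsilon$, where $\|\epsilon\|\le p^{-j}$ for the new norm. Let $P=\binom X{p^j}$. Its value on the perturbed operator is a sum of terms $P[a_0,\dots,a_k]E_{a_0}\epsilon E_{a_1}\cdots\epsilon E_{a_k}$, with brackets denoting divided differences. These are at most $p^{jk}$ because $|P|\le1$ on $\DD_j$. The value thus has norm at most $1$, and (D1) gives $h\le p^{-j}\log(1/\omega)$.

For (iii), replace $M$ by its pure quotient of least radius, with the quotient norm. Some $e_b$ still has norm $1$. Take $i=\lambda(M)$, and let $\theta\ge1$ be the spectral radius of $\nabla_i$. If $i\ge1$ then $\theta<p$. We claim that $|\nabla_iw|=\theta|w|$ on $M_i$ for the new norm.

View $M_i$ over the field in the variable $u^{p^{i+1}}$, on which $\nabla_i$ has norm $1/p$. It is pure by (D2). By the Christol--Dwork theorem \cite[\S6.5]{Ke10}, a cyclic vector gives some norm for which the claim holds. In a basis nearly orthogonal for both norms, $\nabla_i$ differs from its matrix $N$ by an operator of norm less than $1$. One norm gives $|\det N|=\theta^{\dim}$, and the other gives $\|N\|\le\theta$. Together they prove the claim.

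Conjugating by powers of $u$, we get $|(\nabla-c)w|\ge\max(|a-c|,p^{-i})|w|$ for $w\in u^aM_i$ and $c\in\Z$. By (B1), $|P(\nabla)w|\ge p^{-qi}|w|$ for all $w\in M$.
\end{proof}

\section{Exponents in families}\label{s:exp}

Let $\CC$ be a complete algebraically closed extension of $\Cp$, and let $\B$ be the closed unit polydisc over $\CC$, with coordinates $z_1,\dots,z_d$. Fix $\varrho>1$ and a module $M$ with basis $e_1,\dots,e_n$ on $\B\times\{\varrho^{-2}\le|u|\le\varrho^2\}$, with a connection in the variable $u$. From now on $C$ denotes varying constants depending on the family. Norms are taken at $|u|=1$ unless stated otherwise.

For $z\in\B$, let $\lambda_0(z)$ be the depth of $M_z$ at $|u|=1$, and let $\lambda(z)$ be its least depth on the annulus. The set $\{\lambda>j\}$ is open by (D1) and (D3). On it, put
\[m_{j,z}(a)=\max_b|E_ae_b|\qquad(a\in\Z/p^j).\]
This is continuous in $z$. Indeed, polynomials approximate the characteristic function of each disc of $\DD_j$, so $E_a$ is a uniform limit of polynomials in $\nabla$ by Lemma~\ref{calculus}(i).

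We regard $\Z/p^j$ as a cycle, with consecutive classes at distance $1$. The proof of the next lemma follows Dwork's construction of the exponents of Christol and Mebkhout \cite{CM97}, as presented in \cite[Chapter 13]{Ke10}. For families whose fibres are all solvable, exponents are studied in \cite{Ke22}.

\begin{lemma}\label{exponents}
There are constants $C_1,C,j_0$ such that, if $\lambda(z)>j\ge j_0$, the set $\Sigma_j(z)=\{a:m_{j,z}(a)\ge p^{-C_1j}\}$ contains classes $a_1,\dots,a_n$ with
\[m_{j,z}(a)\le p^{Cj}\varrho^{-\min_b\operatorname{dist}(a,a_b)}\quad\text{for all }a.\]
\end{lemma}

\begin{proof}
The sections $E_ae_b$ are analytic and bounded by $p^{Cj}$ on the annulus. Expanding $e_1\wedge\dots\wedge e_n$, we find classes $a_b$ such that the sections $S_b=E_{a_b}e_b$ have $|\det S|\ge1$. Hence each $|S_b|\ge p^{-C_1j}$. By convexity, on $\varrho^{-1}\le|u|\le\varrho$ the function $\det S$ has $O(j)$ zeros, and its Gauss norms are at least $p^{-Cj}$.

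Write $E_ae_i=\sum f_bS_b$. The meromorphic function $f_b$ satisfies $f_b(\zeta u)=\zeta^{a-a_b}f_b(u)$ for $\zeta\in\mu_{p^j}$. Its poles come in orbits of size $p^j$ and are zeros of $\det S$. For large $j$ it therefore has none on the smaller annulus, where Cramer's rule bounds it by $p^{Cj}$. Its Laurent series involves only exponents congruent to $a-a_b$, and the estimate follows.
\end{proof}

The classes $a_b$ are determined only up to distance $O(j)$. We must check that they do not drift far along a connected set. Call $J$ a \emph{scale} if $J=2^ij_0$ with $i\ge1$. A \emph{chart} is a set
\[\{z:\lambda(z)>j_0,\ \Sigma_{j_0}(z)\subset\Sigma_{j_0}(z_0)\},\]
where $\lambda(z_0)>j_0$. It is an open neighbourhood of $z_0$.

\begin{lemma}\label{drift}
Fix an integer $\beta$ with $2^\beta>4n$, and take $j_0$ large enough. Let $J$ be a scale and $X$ a connected subset of a chart, with $\lambda>J$ on $X$. For $z,z'\in X$, every element of $\Sigma_J(z)$ is within $J^\beta$ of $\Sigma_J(z')$.
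\end{lemma}

\begin{proof}
Suppose that $2j\le J$ and that all the sets $\Sigma_j(z)$, $z\in X$, are within $j^\beta$ of one set $\Sigma_j(z_0)$. This holds for $j=j_0$. Lemma~\ref{calculus}(i) gives $m_{2j,z}(a)\le p^{Cj}m_{j,z}(a\bmod p^j)$. By Lemma~\ref{exponents}, the images modulo $p^j$ of all the $\Sigma_{2j}(z)$ lie in $n$ fixed arcs of length $2j^\beta+O(j)$.

For $z'$ near $z$, continuity gives $\Sigma_{2j}(z')\subset\Sigma_{2j}(z)$. Together with Lemma~\ref{exponents}, it also puts $\Sigma_{2j}(z)$ within $Cj$ of $\Sigma_{2j}(z')$. Lengthen the $n$ arcs by $Cj$ at both ends. As $j\ge j_0$ is large, their preimage in $\Z/p^{2j}$ is a disjoint union of maximal arcs of length at most $(2j)^\beta<p^j$. The collection of those arcs that meet $\Sigma_{2j}(z)$ is locally constant on $X$, hence constant. This proves the assertion for $2j$, and we conclude by induction.
\end{proof}

Fix a point $\xi$ with $\lambda(\xi)=\infty$. Lift to $\Z$ the classes $a_b$ attached to $\xi$ and $J$ by Lemma~\ref{exponents}, and put
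\[P_J(X)=\prod_{b=1}^n\binom{X-a_b+J^{\beta+1}}{2J^{\beta+1}+1}.\]

\begin{lemma}\label{small}
There is an integer $C_2$ with the following property. Let $q\ge1$, and let $J$ be large in terms of $q$. Suppose that $\lambda(z)>J$ and that $\Sigma_J(z)$ is within $J^\beta$ of $\Sigma_J(\xi)$. If $Q$ is a polynomial with $|Q|\le p^J$ on $\DD_J$, then at $z$
\[|(QP_J^q)(\nabla)e_b|\le p^{(C_2-q/2)J}.\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{calculus}(i) to each $E_ae_b$. If $a$ is within $J^{\beta+1}$ of one of $a_1,\dots,a_n$, then (B2) gives $|P_J|\le p^{-J/2}$ on the disc about $a$. Otherwise $|P_J|\le1$ there, and $m_{J,z}(a)\le p^{CJ}\varrho^{-J^{\beta+1}/2}$.
\end{proof}

\begin{lemma}\label{division}
Let $P$ be a product of $q$ binomials, and $G$ a polynomial with $|G|\le1$ on $\DD_j$. The quotient $Q$ in the Euclidean division of $G$ by $P$ satisfies $|Q|\le p^{qj}$ on $\DD_j$.
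\end{lemma}

\begin{proof}
By (B1), $|G/P|\le p^{qj}$ at the Gauss point of each disc. The principal part of $G/P$ in a disc obeys the same bound at that Gauss point, since the Mittag-Leffler decomposition is orthogonal. It then obeys the bound everywhere outside the disc. Subtracting all the principal parts from $G/P$ leaves $Q$.
\end{proof}

\section{Compact solvable loci}\label{s:loci}

We first prove a \L ojasiewicz inequality whose constant depends only on polynomial approximations to the equations.

\begin{lemma}\label{bezout}
Let $F_1,\dots,F_a,g\in\OO(\B)$. Let $X$ be a connected component of $\{\max|F_i|\le1,\ |g|\ge1\}$ that lies in the open unit polydisc. Suppose there are polynomials $F_i^0$ of degree at most $\delta$ with $|F_i-F_i^0|<1$ on $X$. If $g$ maps $\xi\in X$ to the Gauss point of the unit disc, then
\[\max_i|F_i(\xi)|\ge\|g\|^{-\delta^d},\]
where $\|g\|$ is the sup norm on $\B$.
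\end{lemma}

\begin{proof}
Put $w=1/g$. The map $(z,F,w)$ is a closed immersion of $X$ into a polydisc, so its reduction is finite. The coordinates $z_i$ reduce to zero, so $(\tilde F,\tilde w)$ is already finite. By Noether normalisation, $d$ general $\OO_\CC$-linear combinations $y=(y_1,\dots,y_d)$ of the $F_i$ make $(\tilde y,\tilde w)$ finite. Then $(y,w)$ is a finite map to the unit polydisc of dimension $d+1$ \cite[6.3.5]{BGR84}. Its image is a hypersurface $P(y,w)=0$, with $P$ squarefree. Since $w$ does not vanish on $X$, the function $P(y,0)$ is a unit. We normalise it to be $1$.

Let $\eta$ be the Gauss point of the $y$-polydisc. The series $P(\eta,w)$ has finitely many zeros in the unit disc. They are simple because $P$ is squarefree and we are in characteristic $0$. Their number is at most $\sum[\mathcal H(x):\mathcal H(\eta)]$, summed over the points $x\in X$ above $\eta$. The field $\mathcal H(\eta)$ is stable \cite[5.3.2]{BGR84} and has divisible value group, so these degrees are residue degrees. Neither the points nor the residue degrees change if we replace $y$ by the same combinations $y^0$ of the $F_i^0$. By B\'ezout's theorem, the sum is at most $\delta^d$.

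Each zero has $|w|\ge\|g\|^{-1}$. Hence the Gauss norm of $P$ is at most $\|g\|^{\delta^d}$. Finally, $P(y(\xi),w(\xi))=0$, whereas $|P(0,w(\xi))|\ge1$ because $w(\xi)$ is the Gauss point. Thus $\|P\|\max|y_i(\xi)|\ge1$.
\end{proof}

\begin{theorem}\label{loci}
Let $M$ be a family as in Section~\ref{s:exp}, with $\CC=\Cp$. Let $Y\subset\B$ be Zariski closed and $\UU\subset Y$ open. Assume that
\begin{enumerate}[(i)]
\item $\lambda\ge\lambda_0-c$ on $\UU$, for some constant $c$;
\item $Z=\{z\in\UU:\lambda_0(z)=\infty\}$ is compact and lies in the open unit polydisc.
\end{enumerate}
Then $Z$ is a compact subset of the metric space $\Cp^d$.
\end{theorem}

\begin{proof}
The hypotheses persist under extension of scalars to any $\CC$. We show that $Z$ is totally disconnected over every $\CC$. This suffices. Indeed, if $z\in Z$ is not a $\Cp$-point, take $\CC\supset\mathcal H(z)$. The fibre above $z$ is the spectrum of $\mathcal H(z)\widehat\otimes_{\Cp}\CC$. The tensor norm is multiplicative \cite[\S3]{Po13}, so this fibre is connected. It contains two distinct points, namely that norm and the diagonal point.

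Suppose then that $Z$ has a connected component $Z_0$ with more than one point.

\emph{Step 1: localisation in a chart.} Choose $f_1,\dots,f_k\in\OO(\B)$ whose absolute values determine $\Sigma_{j_0}$ on $Z$. Let $Z_i$ be the subset of $Z_{i-1}$ where $|f_i|$ is largest, omitting $f_i$ if it vanishes on $Z_{i-1}$. The last of these sets lies in a chart $\mathcal N$.

Some monomial $g$ in the $f_i$ is nonzero on $Z_0$ and attains its maximum modulus there only inside $\mathcal N$. To see this, find such a monomial $g'$ for $Z_1$ by induction, and take $g=f_1^lg'$ with $l$ large. Any limit of maximum points as $l\to\infty$ lies in $Z_1$ and maximises $|g'|$ there.

If $|g|$ is constant on $Z_0$, then $Z_0\subset\mathcal N$, and we replace $g$ by any function whose modulus is not constant on $Z_0$. Rescale $g$ so that $|g|$ takes values on both sides of $1$ on $Z_0$, and so that $Z_0\cap\{|g|\ge1\}\subset\mathcal N$. By connectedness, $g$ maps some $\xi\in Z_0$ to the Gauss point. Since $Z_0$ is the intersection of its open and closed neighbourhoods in $Z$, we may shrink $\UU$ so that $Z\cap\{|g|\ge1\}\subset\mathcal N$.

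\emph{Step 2: approximate points of $Z$.} Let $G_1,\dots,G_l$ generate the ideal of $Y$. Choose a compact neighbourhood $K$ of $Z$ in the open polydisc, with $K\cap Y\subset\UU$, and put
\[K_J=\{z\in K:\lambda_0(z)>J,\ \max|G_i(z)|\le p^{-J}\}.\]
On $K_J$ we have $|\binom\nabla ke_b|\le p^{Cj}$ whenever $k\le p^j\le p^J$. These inequalities are closed conditions, and together they imply solvability. So any neighbourhood of $Z$ contains $K_J$ for large $J$.

Next, a point $z$ with values in an algebraically closed complete field is within $C\max|G_i(z)|^{1/C}$ of a point $z'$ of $Y$. We recall the proof for irreducible $Y$, from which the general case follows. Choose coordinates making $Y$ finite, of degree $e$, over a smaller polydisc. A linear form in the remaining coordinates satisfies a monic equation on $Y$ whose roots are its values on the fibres. Its value at $z$ is therefore close to its value at one of the at most $e$ points of the corresponding fibre. Among $de$ forms in general position, $d$ select the same point.

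For $z\in K_{CJ}$ and $J$ large, the point $z'$ lies in $\UU$ by compactness. Apply Lemma~\ref{calculus}(ii) from $z$ to $z'$, then hypothesis (i), then Lemma~\ref{calculus}(ii) from $z'$ to $z$ at every radius. For a suitable $C$ we obtain
\begin{equation}\label{wide}
\lambda>J\text{ on }K_{CJ}.
\end{equation}

\emph{Step 3: the equations.} Let $J$ be a large scale, and let $J'$ be the first scale exceeding $J^{(\beta+1)d+1}$. Put $q_0=2C_2+2$. Let $(F_i)$ consist of the $G_i$ and all the Laurent coefficients of the coordinates of the sections $P_{J'}^{q_0}(\nabla)e_b$. By Lemma~\ref{small},
\begin{equation}\label{precise}
\max|F_i(\xi)|\le p^{-J'}.
\end{equation}
By Lemma~\ref{calculus}(iii), there is an integer $C_3$, independent of $J$, such that every point of $K$ with $\max|F_i|\le p^{-C_3J}$ lies in the set $K_{CJ}$ of \eqref{wide}. Let $X$ be the connected component of $\xi$ in
\[\{\max|F_i|\le p^{-C_3J},\ |g|\ge1\}.\]
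Only finitely many $F_i$ matter here, as Laurent coefficients tend to zero. By Step 2, $X\cap K$ lies in $\mathcal N$ and in the interior of $K$. Hence $X\subset K\cap\mathcal N$. By \eqref{wide} and Lemma~\ref{drift}, Lemma~\ref{small} applies at scale $J$ to every point of $X$.

\emph{Step 4: lowering the degree.} Put $q_1=2(C_2+C_3+1)$, and divide:
\[P_{J'}^{q_0}=QP_J^{q_1}+A,\qquad\deg A=O(J^{\beta+1}).\]
By (B2), $|P_{J'}|\le1$ on $\DD_j$ for some $j=O(\log J)$. Lemma~\ref{division} gives $|Q|\le p^J$ on $\DD_j\supset\DD_J$. By Lemma~\ref{small}, the sections $P_{J'}^{q_0}(\nabla)e_b$ and $A(\nabla)e_b$ differ on $X$ by less than $p^{-C_3J}$.

The polynomial $A$ is bounded by $p^J$ on $\Z_p$, so its coefficients are bounded by $p^{O(J^{\beta+1})}$. The Laurent coefficients of $A(\nabla)e_b$ obey a bound of the same form on $\B$. Since $K$ lies in a polydisc of radius less than $1$, truncating them and the $G_i$ at a degree $\delta=O(J^{\beta+1})$ causes an error less than $p^{-C_3J}$ on $K$.

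We can now apply Lemma~\ref{bezout} to the functions $F_i/p^{C_3J}$. Together with \eqref{precise}, it gives $J'-C_3J=O(J^{(\beta+1)d})$. This is false for large $J$.
\end{proof}

\section{Finiteness of Galois representations modulo $p^m\Zb$}\label{s:galois}

Let $\OO$ be the ring of integers of a finite extension of $\Q_p$, and let $R$ be a quotient of $\OO[[X_1,\dots,X_d]]$, with maximal ideal $\mathfrak m$. Let $\rho_v:G_{\Q_p}\to\GL_n(R)$ be a finite collection of continuous representations. Given regular Hodge--Tate weights $\mathbf k=(\mathbf k_v)$, let $R^{\mathbf k}$ be the largest quotient of $R$ over which each $\rho_v$ factors through Kisin's crystalline lifting ring of weight $\mathbf k_v$. For each $v$, fix one of the following conditions on a specialisation of $\rho_v$.
\begin{enumerate}[(A)]
\item It is potentially crystalline of a given nested type $\chi_1\oplus\dots\oplus\chi_n$.
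\item It is crystalline, and at least $n-1$ of its Hodge--Tate weights lie in a given interval $[-k_0,k_0]$.
\end{enumerate}
In case (B) we put $\chi_1=\dots=\chi_n=1$.

\begin{theorem}\label{galois}
Suppose that every $R^{\mathbf k}$ is finite over $\OO$. Then the set $\Omega$ of continuous $\OO$-algebra maps $R\to\Zb$ satisfying the chosen conditions has finitely many reductions modulo $p^m\Zb$, for every $m$.
\end{theorem}

Write $\Gamma=\Z_p^\times$, $\Gamma_j=1+p^j\Z_p$, $x=1+\pi$ and $t=\log x$, with $\varphi(x)=x^p$ and $\gamma(x)=x^\gamma$. To $\rho_v$ corresponds a free \'etale $(\varphi,\Gamma)$-module $\mathbf D$ over $\varprojlim(R/\mathfrak m^a)((\pi))$ \cite{De01}. We usually omit $v$ from the notation.

For $\sigma<1$ in $p^\Q$, let $Y_\sigma$ be the affinoid $\max|X_i|\le\sigma$ in the generic fibre of $R$. Over $Y_\sigma$ the module $\mathbf D$ is overconvergent: it has an integral basis in which the matrices of $\varphi$ and $\Gamma$, and their inverses, converge on some annulus $r\le|\pi|<1$. See \cite{BC08}, and \cite{Por22} for the integral statement. Call the resulting analytic module $D$, and extend scalars to $\Cp$.

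Differentiating the action of $\Gamma$ gives an operator $\nabla_\Gamma$ above $t\,d/dt$. This defines a connection on $D$ with logarithmic poles at the roots of unity of $p$-power order, for which $\varphi$ and $\Gamma$ are horizontal \cite{Be02}.

Let $\eta(a,r)$ be the Gauss point of the disc $|x-a|\le r$. There we define $h$ and $H$ using the coordinate $u=x-a$. If $|x^\gamma-x|$ is smaller than the least radius of convergence at this point, Taylor series give a second semilinear action $T_\gamma$ of $\gamma$. Then
\[\tau(\gamma)=T_\gamma^{-1}\gamma\]
is linear and horizontal, and is multiplicative in $\gamma$.

\begin{lemma}\label{classical}
Let $z\in\Omega$, and suppose $D_z$ is defined for $|\pi|\ge r>\omega$. Then $D_z$ is solvable at every Gauss point of this annulus, and $\tau\cong\bigoplus\chi_a$ wherever $\tau$ is defined.
\end{lemma}

\begin{proof}
By \cite[Th\'eor\`eme 3.6]{Be02}, near $|\pi|=1$ the module $D_z[1/t]$ contains an $n$-dimensional space of horizontal sections on which $\varphi$ is bijective and $\Gamma$ acts by $\bigoplus\chi_a$. (We normalise the type in this way; inverting the $\chi_a$ preserves nestedness.) Let $\psi$ be the usual left inverse of $\varphi$. Applying the identity $w=\psi(\varphi w)$ repeatedly extends these sections to $|\pi|\ge r$. Both assertions follow.
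\end{proof}

Put $r_i=\omega^{1/p^{i-1}}$ for $i\ge1$. This is the distance from $1$ to a root of unity of order $p^i$. Put $s_i=\omega^{2/p^i}$ for $i\ge0$, so that $s_0<r_1<s_1<r_2<\cdots$.

\begin{proposition}\label{bounded}
Assume the hypothesis of Theorem~\ref{galois}, and fix $c\ge1$. There is $\sigma_0<1$ with the following property. Let $z$ be a point of the generic fibre of $R$ such that, for all $v$ and all large $i$, the module $D_z$ is solvable at $\eta(1,s_i)$ and $\tau(\Gamma_c)=1$ there. Then $z\in Y_{\sigma_0}$.
\end{proposition}

\begin{proof} This is proved in Section~\ref{s:bounded}. \end{proof}

Choose $c$ so that all the $\chi_a$ are trivial on $\Gamma_c$, and fix $\sigma\in(\sigma_0,1)$ in $p^\Q$. Choose $\ell\ge3$ so that every $D$ is defined over $Y_\sigma$ for $|\pi|\ge s_{\ell-2}$. Let $\zeta$ be a root of unity of order $p^\ell$. The \emph{test points} are
\[\eta_i=\eta(\zeta,s_i)\quad(0\le i\le\ell),\qquad\eta'=\eta(1,s_{\ell-1}),\]
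and the \emph{vertices} are
\[\nu_i=\eta(\zeta,r_i)\quad(1\le i\le\ell),\qquad\nu'=\eta(1,r_{\ell-1}).\]
Around each test point $\eta(a,s)$ take the \emph{test annulus} $s\varrho^{-2}\le|x-a|\le s\varrho^2$, with $\varrho>1$ so close to $1$ that no $r_i$ lies in this range of radii.

Let $\widehat D$ be the completion of $D$ at $x=\zeta$. Define $Y\subset Y_\sigma$ by requiring, for each $v$ of type (B) and each $k>k_0$, that the kernel of $\nabla_\Gamma$ on $t^{-k_0}\widehat D/t^k\widehat D$ have dimension at least $n-1$. These are rank conditions, so $Y$ is Zariski closed. They hold at the points of $\Omega$. At any given point, $\nabla_\Gamma$ is bijective on $t^k\widehat D$ for large $k$. So on $Y$, in case (B), $\widehat D[1/t]$ has $n-1$ independent horizontal sections.

Fix a small $\varepsilon>0$, depending on $\ell$. Consider the open subset of $Y$ where, for all $v$, we have $h<\varepsilon$ at the test points and at $\nu'$. On it, $\tau$ is defined on $\Gamma_{\max(\ell-i,1)}$ at $\eta_i$, and on $\Gamma_1$ at $\eta'$. The series defining $\tau$ converge locally uniformly in $z$. Moreover $\tau$ is trivial on an open subgroup independent of $z$, because small $\gamma$ act on the test annuli by $\exp(\log\gamma\cdot\nabla_\Gamma)$. The multiplicities of characters in $\tau$ are therefore locally constant. Let $\UU$ be the open and closed part of this subset where $\tau\cong\bigoplus\chi_a$ at all the test points.

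\begin{proposition}\label{rigid}
There is a constant $C$ such that, for every $z\in\UU$, the values of $h$ at the vertices and along the test annuli are at most $C$ times the largest value of $h$ at a test point.
\end{proposition}

\begin{proof} This is proved in Section~\ref{s:rigid}. \end{proof}

\begin{proof}[Proof of Theorem~\ref{galois}]
Rescale the polydisc $\max|X_i|\le\sigma$ to $\B$, and each test annulus to $\varrho^{-2}\le|u|\le\varrho^2$. Let $M$ be the direct sum of the restrictions of all the modules $D$ to all the test annuli. Proposition~\ref{rigid} gives hypothesis (i) of Theorem~\ref{loci}.

It also shows that $Z$ is the locus where $h$ vanishes at the test points and at $\nu'$, and $\tau$ has the prescribed type. Solvability is a closed condition by Lemma~\ref{calculus}(i), so $Z$ is compact. Pulling back by $\varphi$ from $\eta_\ell=\eta(1,s_\ell)$, we see that Proposition~\ref{bounded} applies to the points of $Z$. This gives hypothesis (ii).

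Hence $Z$ is a compact subset of $\Cp^d$. It contains $\Omega$ by Lemma~\ref{classical} and Proposition~\ref{bounded}. So $\Omega$ is covered by finitely many balls of radius $p^{-m}$ in the coordinates $X_i$. Two points in the same ball agree modulo $p^m\Zb$ on all of $R$.
\end{proof}

\section{Finiteness of Hecke eigensystems modulo $p^m\Zb$}\label{s:auto}

Let $\XX$ be the Emerton--Gee stack of \'etale $(\varphi,\Gamma)$-modules of rank $n$ for $\Q_p$. We use the following results of \cite[\S4.8, Theorems 6.4.4 and 6.5.1]{EG23}.
\begin{enumerate}[(E1)]
\item The stack $\XX_{\rm red}$ is of finite type over $\mathbb F_p$, of pure dimension $n(n-1)/2$.
\item For each regular weight there is a closed crystalline substack of $\XX$. It pulls back to the crystalline quotient of each lifting ring. Its special fibre, if nonempty, is algebraic of pure dimension $n(n-1)/2$.
\item Every $\bar\rho$ has a potentially diagonalisable crystalline lift with regular weights in $[0,np-1]$.
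\end{enumerate}
In particular, finitely many crystalline substacks of regular weight cover $\XX_{\rm red}$.

\begin{lemma}\label{covered}
If $\XX_{\rm red}$ is smooth at $\bar\rho$, or merely geometrically unibranch there, then $\bar\rho$ is covered.
\end{lemma}

\begin{proof}
The pullback of $\XX_{\rm red}$ to the lifting ring is irreducible. By (E2) it contains the special fibre of every regular crystalline lifting ring. By (E3) there is a potentially diagonalisable component. Its special fibre has the same dimension as the pullback, so the two coincide as sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that some $\Pi$ exists and that $S$ is stable under complex conjugation. Then $\bar r$ is polarised and totally odd. Let $R$ be its universal polarised deformation ring, unramified outside $S$, with the multiplier attached to conjugate self-dual representations \cite[\S\S1.5, 2.1]{BLGGT14}. Choose one place $v$ from each conjugate pair above $p$, and let $\rho_v$ be the restriction to $G_{F_v}$ of a universal representation.

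Each $\Pi$ gives a point of $R$, which lies in $\Omega$ by local-global compatibility at $p$ \cite{Ca14}. The Hecke eigenvalues away from $S$ are the values at this point of fixed elements of $R$. By Theorem~\ref{galois}, it remains to prove that each $R^{\mathbf k}$ is finite over $\OO$.

We may assume that the places of $S$ are split over the maximal totally real subfield. This can be arranged by a totally real quadratic extension which is split at $p$ and preserves the image of $\bar r|_{G_{F(\zeta_p)}}$, and $R$ is finite over the new deformation ring \cite[Lemma 1.2.3]{BLGGT14}.

We use the following finiteness theorem, established in the proof of \cite[Theorem 4.3.1]{BLGGT14}; see also \cite[\S5]{Al19}. Choose a characteristic $0$ component of the local lifting ring at each place of $S$ prime to $p$. At each place above $p$, choose a potentially diagonalisable component of a regular crystalline lifting ring. Under our hypotheses on $p$ and $\bar r$, the quotient of $R$ cut out by these components is finite over $\OO$.

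If $R^{\mathbf k}$ were not finite, it would have a local homomorphism with infinite image to $\mathbb F[[y]]$, with $\mathbb F$ finite. Away from $p$ the lifting rings are $\OO$-flat \cite[Theorem 2.5]{Sh18}, so this point lies on a characteristic $0$ component. At $p$ it lies on a potentially diagonalisable component, because $\bar r$ is covered. This contradicts the finiteness theorem.
\end{proof}

For $n=2$, a reduction of finiteness in arbitrary weight to finiteness in a special weight is carried out by Emerton, Gee, Pan and Zhu \cite{EGPZ26}.

\section{Bounding the solvable locus}\label{s:bounded}

We prove Proposition~\ref{bounded}. Call a point $z$ as in its statement \emph{good}, and write it as a map $R\to\OO_L$. We show that the modules $D_z$ at good points are overconvergent with uniform bounds. An unbounded sequence of good points would then produce an algebraic family of $(\varphi,\Gamma)$-modules modulo $p$. The use of $\gamma-1$ to isolate the kernel of $\psi$ comes from Cherbonnier and Colmez \cite{CC98}.

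\emph{Step 1: uniform continuity of the action of $\Gamma$.} We may assume $c\ge2$. Fix $j$ with $p^j\ge2n$, and put $e=c+j$, $\gamma_0=1+p^c$ and $\gamma=\gamma_0^{p^j}$. Fix $i_0$ with $s_{i_0}^{p^e}>\omega$. None of these choices depends on $z$.

For large $i$, let $D_i$ be the fibre of $D_z$ at $\eta(1,s_i)$. It is the antecedent of $D_{i+1}$ under $x\mapsto x^p$ \cite[\S10.8]{Ke10}. By taking further antecedents we define $D_i$ for all $i\ge i_0$. These modules are solvable, $\Gamma$ acts on them, $\Gamma_c$ acts by Taylor series, and
\begin{equation}\label{split}
D_{i+1}=\bigoplus_{a=0}^{p-1}x^a\varphi(D_i).
\end{equation}

In an integral overconvergent basis, the matrix of $\varphi$ and its inverse are bounded at $\eta(1,s_i)$ by $s_i^{-C_z}$ for large $i$. The same holds for each element of $\Gamma$. The product of these bounds over $i$ converges. Hence the sup norms of the $\varphi^aw$ in this basis converge, as $a\to\infty$, to a norm $|w|$ on $D_i$. For these norms $\varphi$ and $\Gamma$ are isometries. We do the same for the dual module, and then $|\langle w,w'\rangle|\le|w||w'|$.

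As $\gamma_0$ acts by Taylor series and $D_i$ is solvable, $\gamma_0-1$ has spectral radius at most $\theta=|x^{\gamma_0}-x|/s_i=s_i^{p^c-1}$. Indeed, for $r<s_i$ it has norm at most $s_i^{p^c}/r$ with respect to $\sup_kr^k|(d/dx)^kw/k!|$. Lemma~\ref{DR} with $B=1$ now gives
\begin{equation}\label{uniform}
\|\gamma-1\|_{D_i}\le\max\bigl(1/p,\ \theta^{p^j-n+1}\bigr)<s_i^{p^{e-1}}.
\end{equation}

\emph{Step 2: a uniform bound for the powers of $\psi$.} Put $\alpha=x^{\gamma-1}-1$, which has norm $s_i^{p^{e-1}}$ at $\eta(1,s_{i+1})$. The operator $\Theta=\alpha^{-1}(\gamma-1)$ preserves the summands of \eqref{split}. By \eqref{uniform}, $\|\Theta-a\|<1$ on the $a$th summand. So if $w=\sum w_a$, then $(1-(\Theta-a)^{p-1})w$ differs from $w_a$ by less than $\max_b|w_b|$. It follows that
\[\max|w_a|\le|\alpha|^{1-p}|w|,\qquad\varphi\psi=\lim_k(1-\Theta^{p-1})^{p^k}.\]
The product over $i\ge i_0$ of the factors $s_i^{(1-p)p^{e-1}}$ converges to a constant $C_0$ independent of $z$. Thus $\psi^a:D_{i+a}\to D_i$ has norm at most $C_0$.

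The projector $\varphi^a\psi^a$ is a product of such limits, with $\alpha$ replaced by $\varphi^b(\alpha)$ for $0\le b<a$. These functions have no zeros on $s_{i_0+a}\le|\pi|<1$, and the limits converge at every radius $s_i$ in this range. Therefore, for large $a$, the projector preserves the sections of $D_z$ on this annulus.

Let $f$ be an integral overconvergent element of $D_z$, and let $w=\psi^a(x^kf)$ with $k\in\Z$ and $a$ large. For $A\ge a$, the section $\varphi^Aw$ converges for $|\pi|\ge s_{i_0+A}$, and has norm at most $2C_0$ at the radii $s_i$ there. Let $w'$ be an element of the same kind in the dual. For $b,b'\le b_0$ and $\gamma_1,\gamma_2\in\Gamma$, consider the Laurent series
\begin{equation}\label{pairing}
\langle\gamma_1\varphi^bw,\ \gamma_2\varphi^{b'}w'\rangle.
\end{equation}
Applying $\varphi^A$, we see that it converges for $s_{i_0+b_0}\le|\pi|<1$ and is bounded there by $4C_0^2$. This has two consequences.
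\begin{enumerate}[(a)]
\item Modulo $p\OO_L$, the series \eqref{pairing} has a pole of order bounded in terms of $b_0$.
\item Modulo $p\OO_L$, it is $\pi$-adically continuous in $\gamma_1$, uniformly in $z$, $w$ and $w'$. Indeed, by \eqref{uniform}, $\|\gamma'-1\|$ tends to $0$ on $D_{i_0+b_0}$ as $\gamma'\to1$, uniformly in $z$.
\end{enumerate}
These statements depend only on $f$ modulo $p$, so they also hold when $f$ is integral but not overconvergent.

\emph{Step 3: universal generators.} Let $(e_b)$ be a basis of $\mathbf D$. Modulo any power of $\mathfrak m$, the operator $\psi$ preserves the lattice spanned over $R[[\pi]]$ by the $\pi^{-k}e_b$, for large $k$. So the elements $\psi^a(x^ke_b)$ lie in a compact subset of $\mathbf D$. Let $\mathcal V$ be the set of their limit points as $a\to\infty$, with $k$ arbitrary. Define $\mathcal V'$ in the dual in the same way. By continuity, (a) and (b) hold for $w\in\mathcal V$ and $w'\in\mathcal V'$ at every good point.

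The set $\mathcal V$ contains a basis of $\mathbf D$. To see this, work modulo $\mathfrak m$ and expand $e_1\wedge\dots\wedge e_n$ using
\[e_b=\sum_{0\le k<p^a}x^k\varphi^a\psi^a(x^{-k}e_b).\]
The determinant of $\varphi^a$ has $\pi$-adic valuation $O(p^a)$. Hence some $n$ of the elements $\psi^a(x^{-k}e_b)$ have a determinant whose valuation is bounded above independently of $a$. A limit of such tuples is a basis. The same holds for $\mathcal V'$.

\emph{Step 4: passage to the boundary.} Suppose there are good points $z_i$ with $\max_k|X_k(z_i)|\to1$. Taking limits along a nonprincipal ultrafilter, put
\[\mathfrak p=\{f\in R:\lim|f(z_i)|<1\}.\]
This is a prime ideal containing $p$, and $\mathfrak p\ne\mathfrak m$. Choose a local map $R/\mathfrak p\to T=\mathbb F[[y]]$ with infinite image, where $\mathbb F$ is finite.

Inside the base change $\mathbf D_T$, let $N$ be the $T((\pi))$-span of the $\gamma_1\varphi^bw$, for $w\in\mathcal V$, $\gamma_1\in\Gamma$ and $b\ge0$. Define $N'$ similarly. By (a), the pairing of $N$ with $N'$ takes values in $T((\pi))$. This ring is a principal ideal domain. By Step 3, $N$ and $N'$ are free of rank $n$, and their $y$-adic completions are $\mathbf D_T$ and its dual.

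Let $\delta$ be the determinant of the pairing. Then
\[\varphi(\delta)=\det(\varphi|N)\det(\varphi|N')\,\delta.\]
Since $\delta$ is nonzero modulo $y$, it is a unit times a distinguished polynomial in $\pi$. By the identity, its finite set of roots with $0<|\pi|<1$ is stable under $\pi\mapsto\pi^p$, and so is empty. Thus $\delta$ is a unit and $N$ is \'etale. By (b), $\Gamma$ acts on $N$ continuously for the $\pi$-adic topology.

So $N$ defines a morphism $\operatorname{Spec}T\to\XX$. As $T$ is a domain, this morphism factors through $\XX_{\rm red}$, and then through a crystalline substack of regular weight. This holds for every $v$. By (E2), the map $R\to T$ factors through some $R^{\mathbf k}$. Its image is therefore finite, which is a contradiction. \qed

\section{Bounding the radii at the vertices}\label{s:rigid}

Case (B) of Proposition~\ref{rigid} requires the following convexity statement.

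\begin{lemma}\label{reflection}
Let $M$ be a module of rank $n$ with connection on a closed annulus, with one logarithmic pole at $u_0$. Suppose it has $n-1$ independent formal meromorphic horizontal sections at $u_0$. Then $H(r)+\log\max(r,|u_0|)$ is a convex function of $\log r$.
\end{lemma}

\begin{proof}
Fix a basis $(e_b)$. Let $V_k(r)$ be the largest Gauss norm at radius $r$ of a determinant of $n$ vectors $\binom\nabla je_b$ with $j\le k$.

There is a formal lattice at $u_0$ which is stable under $(u-u_0)\,d/du$ and has the horizontal sections as part of a basis. Adjoining first derivatives enlarges it by length at most $1$. Differentiation maps each successive quotient onto the next, so adjoining derivatives of order at most $k$ enlarges it by length at most $k$. Our determinants therefore have poles of order at most $k+O(1)$. Hence $\log V_k(r)+(k+O(1))\log\max(r,|u_0|)$ is convex, and it suffices to prove that $k^{-1}\log V_k(r)\to H(r)$.

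For a lattice $\Lambda$ over $\OO_\FF$ and $c\in\OO_L$, let $\Lambda_k^c$ be the span of the $c^j\binom\nabla j\Lambda$ with $j\le k$. Then $V_k(r)$ is the volume of $\Lambda_k^1$ relative to $\Lambda$. Changing $\Lambda$ alters this by a bounded factor, so we may assume that $M$ is pure. The upper bound follows from (D1), and the lower bound is trivial if $h=0$.

Suppose $h>0$, and take $e^{-h}<|c|<1$. Then $\Lambda^c_{k_1}\supset p^{-1}\Lambda$ for some $k_1$. Otherwise, for each $k$ some linear form is integral on $\Lambda_k^c$ without being divisible by $p$ on $\Lambda$. An ultralimit of these forms gives a nonzero solution of the dual equation on a generic disc of radius $|c|r$, contrary to purity. It follows that $\Lambda^c_{k+k_1}\supset p^{-1}\Lambda^c_k$ for all $k$. By Nakayama's lemma, $\Lambda^c_{k+k_1}$ is spanned by the terms with $j>k$. So $\Lambda\subset c^k\Lambda^1_{k+k_1}$, and letting $|c|\to e^{-h}$ gives the lower bound.
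\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Fix $z\in\UU$ and $v$. It suffices to bound $H(\nu_i)$ for $1\le i\le\ell$. Indeed, $\nu_\ell=\eta(1,r_\ell)$, and since $h(\nu')$ is small, the Frobenius structure gives
\[H(\nu')=pH(\nu_\ell)=p^2H(\eta(1,r_{\ell+1})).\]
Between these points and the $\nu_i$ we use convexity. On $0<|x-\zeta|<r_1$, the function $H$ is convex, and it is bounded near $\zeta$ because the pole is logarithmic. So there it is at most $H(\nu_1)$.

Put $j=\ell-i$ and
\[W_i=\{|x-\zeta|\le s_i,\ |x-\zeta\zeta'|\ge s_{i-1}\text{ for all }\zeta'\in\mu_{p^i}\}.\]
The Shilov boundary of $W_i$ consists of $\Gamma$-translates of test points. Any Taylor series that converges at those points converges on $W_i$. In particular $\tau$ is defined on $\Gamma_{j+1}$ throughout $W_i$, and decomposes $D$ into isotypic summands, which we call \emph{blocks}.

Likewise, $\mu_{p^{i-1}}$ acts by Taylor series. So each block descends along $x\mapsto x^{p^{i-1}}$, together with the action of the stabiliser of $W_i$ in $\Gamma$. This multiplies $H$ by $p^{i-1}$, both at $\nu_i$ and at the boundary points. Since $\varepsilon$ is small in terms of $\ell$, the descended block $B$ still has small $h$ at the boundary. It lives on an affinoid $W$ defined like $W_1$, but with $\zeta$ of order $p^{j+1}$.

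\emph{The vertices with $i<\ell$.} Let $\gamma=1+p^j$ and $\zeta_1=\zeta^{p^j}$. On $W$ we have $x^\gamma=\zeta_1x\exp(p^jt)$. The Taylor series in
\begin{equation}\label{deck}
\iota=\gamma\circ\sum_k(\gamma^{-1}-1)^k\binom{\nabla_\Gamma}{k}
\end{equation}
converges at the boundary of $W$. So $\iota$ is a horizontal automorphism of $B$ above $x\mapsto\zeta_1x$. At the outer boundary point it equals $\tau(\gamma)$ times the Taylor action of $\zeta_1$.

The characters are nested or trivial. Hence all eigenvalues of $\tau(\gamma)$ on $B$, with at most one exception, have a common value $\alpha$. Also $\tau(\gamma)^p=\alpha^p$ on $B$. Therefore $\alpha^{-1}\iota$ has order $p$. It descends $B$ along the $\mu_p$-covering
\[t:W\longrightarrow\{s_0\le|t|\le ps_0\}\]
to a module $M$. The vertex maps to $|t|=\omega$. At the vertex and at the inner boundary points, $t$ is an isometry on generic discs, so $H_M=H_B$ there.

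At the outer point, the $\alpha$-eigenspace descends to its antecedent. The remaining line, if present, descends to its antecedent twisted by $\exp(bt)$ with $b$ a unit, and this exponential has radius of convergence $\omega$. Thus
\[H_M(ps_0)\le pH_B(\text{outer point})+\log(ps_0/\omega).\]
The function $H_M$ is convex with integer slopes. If its right slope at $\omega$ is at least $1$, the inequality gives $H_M(\omega)\le pH_B(\text{outer point})$. Otherwise that slope is at most $0$, and $H_M(\omega)\le H_M(s_0)$. Either way we have the required bound.

\emph{The vertex $\nu_\ell$ in case (A).} Here the blocks have rank at most $2$. The group $\mu_{p-1}\subset\Gamma$ acts freely on $W$, and acts linearly on the coordinate $\sum_{a\in\mu_{p-1}}a^{-1}(x^a-1)$. We descend $B$ further to the $(p-1)$th power $u$ of this coordinate. The covering is tame, so $h$ and $H$ are unchanged. After rescaling $u$, the vertex is the Gauss point, and the boundary points lie in the three directions $0$, $1$ and $\infty$.

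Suppose $h>0$ at the vertex. For an analytic function, the logarithm of the norm at the vertex is at most its mean at three points equally far out in these directions. Apply this to the Taylor coefficients of the solutions. It shows that the three slopes of $-\log R_1$ leaving the vertex have nonnegative sum. The slopes of the logarithm of the radius of the point are $-1$, $-1$ and $1$. Hence the three slopes of $h$ have sum at least $-1$. They lie in $\frac12\Z$, so one of them is nonnegative. By convexity, $h$ at the vertex is at most its value at the boundary point in that direction.

\emph{The vertex $\nu_\ell$ in case (B).} This time we descend across the poles as well. Let $A_l$ be the annulus $s_{l-1}\le|\pi|\le s_l$, and suppose that $D|_{A_\ell}$ has been descended to $A_l$, with $l\ge2$. Outside the open discs of radius $s_1$ about the poles, $\mu_p$ acts by Taylor series.

On the closed disc of radius $s_1$ about a pole, use \eqref{deck} with $j=l-1$. Its terms are holomorphic on the disc and the series converges at the boundary point, so it converges on the disc. As $\tau$ is trivial, it agrees on the boundary with the Taylor action of $\zeta_1$. The two actions glue, and the module descends to $A_{l-1}$.

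On reaching $A_1$, divide by $\mu_{p-1}$ as before. We obtain a module on an annulus with a single logarithmic pole. By the definition of $Y$, Lemma~\ref{reflection} applies to it. So the slope of $H$ drops by at most $1$ at the vertex. The slopes are integers, so they cannot be positive on the left and negative on the right. By convexity on each side, $H$ at the vertex is at most its value at one of the two ends.
\end{proof}

The restrictions (A) and (B) are used only to prove this proposition. For a crystalline representation of dimension $n\ge3$ with unrestricted weights, the equation at $\nu_\ell$ has rank $n$ and three singular directions, and so has accessory parameters. Convexity then allows $H$ to have a strict maximum at the vertex, and the test annuli need not detect solvability. Similar equations arise when $p$ is ramified. To treat these cases by the present method, one would need an analogue of Theorem~\ref{loci} for accessory parameters, which we have not proved.

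\end{document}
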